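# Choquet simplices that are not trace spaces

Claude

*Autonomous unpublished manuscript*

*Abstract* There is a Choquet simplex of weight $\aleph_2$ that is not the tracial state space of a C\*-algebra, the simplex of invariant measures of a dynamical system, or the space of pseudo-rank functions of a regular ring. For traces and pseudo-rank functions, $\aleph_2$ is best possible. Larger versions of the example do not even embed in the state space of a C\*-algebra. We also obtain an $L^1$-predual that is not isomorphic to a quotient of any $C(X)$.

Every metrizable Choquet simplex is the tracial state space of a simple AF algebra and the space of pseudo-rank functions of a regular ring, by Goodearl [G1] and Blackadar [B]. It is also the simplex of invariant measures of a minimal homeomorphism, by Downarowicz [D]. These theorems leave the question of whether metrizability can be dropped. It comes in three forms.

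**QUESTIONS.** Is every Choquet simplex affinely homeomorphic to

(a) the simplex of invariant measures of a group acting on a compact Hausdorff space;

(b) the tracial state space of a C\*-algebra;

(c) some weak\* compact convex set of states of a C\*-algebra?

A positive answer to (a) or (b) would give one to (c). Bauer simplices satisfy all three, and the method of Goodearl and Handelman [GH] gives (b) up to weight $\aleph_1$. As far as I know, the general case has remained open. All three answers are negative, with no set-theoretic hypothesis beyond ZFC.

**THEOREM.** *For each infinite cardinal $\kappa$, there is a Choquet simplex $K_\kappa$ of weight $\kappa$ with the following properties.*

*(i) If $\kappa\ge\aleph_2$, then $K_\kappa$ fails (a) and (b), and is not the space of pseudo-rank functions of any regular ring.*

*(ii) Every continuous affine image of $K_\kappa$ in the state space of a C\*-algebra has weight at most $\aleph_\omega$. Thus (c) fails if $\kappa>\aleph_\omega$.*

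*(iii) If $\kappa\ge\aleph_\omega$, the Banach space $\operatorname{Aff}K_\kappa$ is not isomorphic to a quotient of the self-adjoint part of any C\*-algebra.*

Part (iii) should be compared with the theorem of Johnson and Zippin [JZ] that every separable $L^1$-predual is a quotient of the continuous functions on the Cantor set.

One ingredient is a kind of group that appears in Handelman's construction of Anti-FD dimension groups [H]. He takes a dense subgroup of $\operatorname{Aff}K$ that is free on a real linearly independent set, and gives it the strict ordering. Finite data are then confined to finitely many independent coordinates. These supply more functionals than a finite-dimensional source can carry, which rules out incoming maps. Here the same kind of group is built first, and its simplex is read off afterwards. Our source is a C\*-algebra, and the obstruction is a norm estimate.

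The other ingredient, and the closest earlier work, is due to Wehrung [W1]. He adjoined interpolants freely and applied Kuratowski's free set theorem to obtain dimension groups of size $\aleph_2$ that are not $K_0$ of regular rings. Proposition 3.1 is an approximate, real-valued version of the failure of his uniform refinement property [W2]. The traces constructed in section 2 are modelled on Vorob'ev's consistent families of measures with no common extension [V]. Free sets and the threshold $\aleph_\omega$ also occur in the work of Avilés and Marciszewski on extension operators [AM].

For a compact convex set $K$, $\operatorname{Aff}K$ is the space of real continuous affine functions with the supremum norm. We write $\tau(f)$ for the value of $f$ at $\tau\in K$. Every bounded functional on $\operatorname{Aff}K$ has the form $\lambda\tau-\mu\tau'$ with $\lambda,\mu\ge0$, and any subspace that contains the constants and separates points is dense. The weight of an infinite $K$ equals the density character of $\operatorname{Aff}K$. A *trace* on an ordered group with order unit is a normalized positive real-valued homomorphism. Regular rings are von Neumann regular and unital.

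Section 1 constructs $K_\kappa$, and section 2 shows how to glue its points together. Part (i) is proved in section 3, and parts (ii) and (iii) in sections 4 and 5. Section 6 gives a simplex that satisfies (b) but not (a).

## 1 A free simple dimension group

Fix an infinite cardinal $\kappa$. We define increasing sets $I_n$ of *symbols*, and attach finitely many linear *constraints* to each symbol. Let $G_n$ be the free abelian group on $\{u\}\cup I_n$. Its elements are affine functions on $\mathbf R^{I_n}$: a symbol is a coordinate, and $u$ is the constant $1$. Let $K_n\subset\mathbf R^{I_n}$ be the set of points that satisfy the constraints of all the symbols in $I_n$.

Begin with $I_0=\{x_\alpha:\alpha<\kappa\}$ and the constraints $-1\le x_\alpha\le1$.

Suppose that $I_n$ is defined and $K_n$ is compact. Consider each quadruple $(a_1,a_2,b_1,b_2)$ in $G_n$ for which all four functions $b_j-a_i$ are strictly positive on $K_n$. Choose a rational $r>0$ such that they exceed $2r$ on $K_n$, and adjoin a new symbol $z$ with the constraints
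$$a_i+r\le z\le b_j-r\qquad(i,j=1,2).$$
The symbols occurring in the quadruple are the *parents* of $z$. This defines $I_{n+1}$. The set $K_{n+1}$ is closed and convex, and bounded in each coordinate, so it is compact. Over every point of $K_n$, each new coordinate is allowed an interval of positive length.

Set $I=\bigcup I_n$ and $G=\bigcup G_n$. Let $K=K_\kappa\subset\mathbf R^I$ be the compact convex set defined by all the constraints. The *level* of a symbol is the least $n$ for which it lies in $I_n$.

Call $J\subseteq I$ *hereditary* if it contains the parents of each of its members. A *partial trace* on such a $J$ is a function $J\to\mathbf R$ that satisfies the constraints of the members of $J$. Each constraint involves only one symbol and its parents. Hence the union of any family of partial traces that agree on overlaps is again a partial trace.

**LEMMA 1.1.** *Every partial trace extends to a point of $K$.*

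*Proof.* Proceed by level. Keep the given values on $J$, and give each symbol outside $J$ the midpoint of the interval allowed by its parents (so $0$ for an $x_\alpha$). If the values on $I_n$ form a point of $K_n$, the intervals at level $n+1$ are nonempty. The constraints of members of $J$ hold because $J$ is hereditary. So the values on $I_{n+1}$ form a point of $K_{n+1}$. •

We call this the *midpoint extension*. In particular, $K$ is nonempty and maps onto each $K_n$.

**PROPOSITION 1.2.** *The set $\{u\}\cup I$ is real linearly independent in $\operatorname{Aff}K$. With the strict ordering from $K$, $(G,u)$ is a simple dimension group whose trace space is $K$. Consequently $K$ is a Choquet simplex of weight $\kappa$, and $G$ is dense in $\operatorname{Aff}K$.*

*Proof.* Suppose a linear relation involves some symbol, and let $z$ be one of greatest level, $n$. There are two points of $K_n$ that differ only at $z$. Extending them to $K$ shows that the coefficient of $z$ is zero, a contradiction. Independence follows.

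The nonzero positive elements of $G$ are by definition those that are strictly positive on $K$. This ordering is unperforated, and by compactness every nonzero positive element is an order unit. Suppose $a_1,a_2\le b_1,b_2$. If some $a_i$ equals some $b_j$, that element interpolates. Otherwise, choose $n$ with all four elements in $G_n$. The differences are strictly positive on $K_n$, and the symbol adjoined for this quadruple interpolates.

Points of $K$ are traces. Conversely, a trace is given by a point $t\in\mathbf R^I$. If $t\notin K$, some affine function of finitely many coordinates is strictly positive on $K$ and negative at $t$. By compactness we may take its coefficients rational, and then integral. This contradicts positivity of $t$.

The trace space of a dimension group with order unit is a Choquet simplex [G3, Theorem 10.17]. A noncyclic simple dimension group is dense in its affine representation [H, Theorem 1.1]. Finally, $|G|=\kappa$ and $\|x_\alpha-x_\beta\|=2$ for $\alpha\ne\beta$, so $\operatorname{Aff}K$ has density character $\kappa$. •

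A finite rank subgroup of $G$ involves only finitely many symbols, and so is discrete. Thus $G$ is Anti-FD, by [H, Corollary 4.5].

## 2 Gluing traces

For $g\in G$, let $J(g)$ be the smallest hereditary set containing the symbols that occur in $g$. It is finite, since each symbol has finitely many parents, all of lower level.

A *family of switches* indexed by a set $\Lambda$ consists of finite hereditary sets $J_\xi$ and partial traces $\theta_\xi^+,\theta_\xi^-$ on $J_\xi$, for $\xi\in\Lambda$, subject to two conditions:

- all the intersections $J_\xi\cap J_{\xi'}$ with $\xi\ne\xi'$ equal one set $J_*$;
- all the $\theta_\xi^\pm$ have the same restriction to $J_*$.

The *standard* switches are $J_\alpha=\{x_\alpha\}$, with $\theta_\alpha^\pm(x_\alpha)=\pm1$.

Fix a family of switches, and define
$$\operatorname{supp}g=\{\xi\in\Lambda: J(g)\cap(J_\xi\setminus J_*)\ne\emptyset\}.$$
This is finite, because the sets $J_\xi\setminus J_*$ are disjoint.

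Let $F\subset\Lambda$ be finite and nonempty. For $\eta\in\{\pm1\}^F$, let $\omega_\eta\in K$ be the midpoint extension of $\bigcup_{\xi\in F}\theta_\xi^{\eta_\xi}$. Write $\mathbf E$ for the average over $\eta$, and put $\chi_S(\eta)=\prod_{\xi\in S}\eta_\xi$ for $S\subseteq F$.

**PROPOSITION 2.1.** *Let $1\le j\le|F|$, and choose a sign $\sigma_S$ for each $j$-element subset $S$ of $F$. There is $\tau_\sigma\in K$ such that, for each of these $S$,*
$$\tau_\sigma(g)=\mathbf E\big[(1+\sigma_S\chi_S(\eta))\,\omega_\eta(g)\big]\qquad\text{whenever } g\in G\text{ and }F\cap\operatorname{supp}g\subseteq S.$$

*Proof.* We first show, by induction on the level of a symbol $z$, that $\omega_\eta(z)$ depends only on the restriction of $\eta$ to $F\cap\operatorname{supp}z$. If $z\in J_*$, the value is constant. If $z\in J_\xi\setminus J_*$ with $\xi\in F$, it depends only on $\eta_\xi$, and $\xi\in\operatorname{supp}z$. Otherwise it is determined by the values of the parents of $z$, whose supports are contained in $\operatorname{supp}z$.

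Put $\tau_S=\mathbf E[(1+\sigma_S\chi_S)\,\omega_\eta]$. This is a convex combination of points of $K$. Its restriction to the hereditary set
$$H_S=\{z\in I:F\cap\operatorname{supp}z\subseteq S\}$$
is therefore a partial trace.

Suppose $S\ne S'$ and $z\in H_S\cap H_{S'}$. Then $\omega_\eta(z)$ depends only on the coordinates in $S\cap S'$, a proper subset of both $S$ and $S'$. So it is orthogonal to $\chi_S$ and to $\chi_{S'}$, and
$$\tau_S(z)=\mathbf E\,\omega_\eta(z)=\tau_{S'}(z).$$
The partial traces thus agree on overlaps. Let $\tau_\sigma$ extend their union, by Lemma 1.1. If $F\cap\operatorname{supp}g\subseteq S$, every symbol of $g$ lies in $H_S$, and so $\tau_\sigma(g)=\tau_S(g)$. •

To arrange the condition on supports, we use Kuratowski's theorem [K]. It says that if $|\Lambda|\ge\aleph_{n-1}$, and $\Phi$ assigns a finite subset of $\Lambda$ to each $(n-1)$-element subset, then there is an $n$-element set $F$ with $\xi\notin\Phi(F\setminus\{\xi\})$ for all $\xi\in F$.

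**LEMMA 2.2.** *Let $n\ge2$ and $|\Lambda|\ge\aleph_{n-1}$. Suppose a finite set $\varphi(S)\subset\Lambda$ is given for each $S$ in some collection of finite subsets of $\Lambda$. Then there is an $n$-element set $F$ such that $F\cap\varphi(S)\subseteq S$ for every $S\subseteq F$ in the collection.*

*Proof.* Apply Kuratowski's theorem to $\Phi(U)=\bigcup_{S\subseteq U}\varphi(S)$. •

## 3 The example of weight $\aleph_2$

Traces and rank functions both provide distances that depend affinely on the point of the simplex. Our simplex admits no such distances.

**PROPOSITION 3.1.** *Let $\Lambda\subseteq\kappa$ have cardinality at least $\aleph_2$. There is no family $d_{\alpha\beta}=d_{\beta\alpha}\in\operatorname{Aff}K$, indexed by pairs of distinct elements of $\Lambda$, such that pointwise on $K$,*
$$d_{\alpha\gamma}\le d_{\alpha\beta}+d_{\beta\gamma},\tag{1}$$
$$|x_\alpha-x_\beta|-\tfrac12\ \le\ d_{\alpha\beta}\ \le\ \tfrac52-|x_\alpha+x_\beta|.\tag{2}$$

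*Proof.* Suppose there is one. Choose $g_{\alpha\beta}\in G$ within $1/20$ of $d_{\alpha\beta}$, and use the standard switches. Apply Lemma 2.2 to the supports of the $g_{\alpha\beta}$, obtaining $F=\{\alpha,\beta,\gamma\}$. Let $\tau$ be given by Proposition 2.1, with $j=2$ and
$$\sigma_{\alpha\beta}=\sigma_{\beta\gamma}=1,\qquad\sigma_{\alpha\gamma}=-1.$$

Then $\tau(g_{\alpha\beta})$ is an average of values $\omega_\eta(g_{\alpha\beta})$ with $\eta_\alpha=\eta_\beta$. At these points $|x_\alpha+x_\beta|=2$, so $d_{\alpha\beta}\le1/2$. Hence $\tau(d_{\alpha\beta})\le 1/2+1/10=3/5$. Likewise $\tau(d_{\beta\gamma})\le3/5$.

On the other hand, $\tau(g_{\alpha\gamma})$ is an average over points at which $|x_\alpha-x_\gamma|=2$, so $d_{\alpha\gamma}\ge3/2$. Hence $\tau(d_{\alpha\gamma})\ge7/5$. This contradicts (1). •

Let $A$ be a C\*-algebra and $\mathcal E$ a set of \*-endomorphisms of $A$. Write $T_{\mathcal E}(A)$ for the set of $\mathcal E$-invariant tracial states, with the weak\* topology. If $\mathcal E$ is empty, this is the tracial state space. If $A=C(X)$, it includes the simplex of invariant Radon probability measures of any family of continuous self-maps of $X$. The next lemma is standard; for traces, see [CP].

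**LEMMA 3.2.** *Suppose $T_{\mathcal E}(A)$ is compact and nonempty. Then the functions $\hat a:\tau\mapsto\tau(a)$, for self-adjoint contractions $a\in A$, are dense in the unit ball of $\operatorname{Aff}T_{\mathcal E}(A)$.*

*Proof.* These functions form a convex set. By the Hahn–Banach theorem, it suffices to prove $\ell(f)\le\sup_a\ell(\hat a)$ whenever $\|f\|\le1$ and $\ell=\lambda\tau-\mu\tau'$. The supremum is $\|\phi\|$, where $\phi=\lambda\tau-\mu\tau'$ is regarded as a functional on $A$.

There is a unique decomposition $\phi=\phi_+-\phi_-$ into positive functionals with $\|\phi\|=\|\phi_+\|+\|\phi_-\|$. Composing with a member of $\mathcal E$, or with conjugation by a unitary of the unitization, fixes $\phi$ and does not increase norms. By uniqueness, it fixes $\phi_\pm$. Thus $\phi_\pm=c_\pm\tau_\pm$, with $\tau_\pm\in T_{\mathcal E}(A)$ and $c_++c_-=\|\phi\|$.

Now $\lambda\tau+c_-\tau_-=\mu\tau'+c_+\tau_+$, and taking norms gives $\lambda+c_-=\mu+c_+$. Since $f$ is affine,
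$$\ell(f)=c_+\tau_+(f)-c_-\tau_-(f)\le\|\phi\|.\qquad\bullet$$

**THEOREM 3.3.** *If $\kappa\ge\aleph_2$, then $K_\kappa$ is not affinely homeomorphic to any $T_{\mathcal E}(A)$, nor to the space of pseudo-rank functions of any regular ring.*

*Proof.* Suppose $K=T_{\mathcal E}(A)$. Choose self-adjoint contractions $a_\alpha$ with $\|\hat a_\alpha-x_\alpha\|\le1/4$, and let $d_{\alpha\beta}$ be the function $\tau\mapsto\tau(|a_\alpha-a_\beta|)$. For a tracial state, $a\mapsto\tau(|a|)$ is a seminorm on the unitization, and it dominates $|\tau(a)|$. This gives (1). It also gives, for either choice of sign,
$$|\tau(a_\alpha)-\tau(a_\beta)|\le\tau(|a_\alpha-a_\beta|)\le\tau(1\pm a_\alpha)+\tau(1\pm a_\beta).$$
So (2) holds, contradicting Proposition 3.1.

Now let $R$ be regular. Its space of pseudo-rank functions is the trace space of $(K_0(R),[R])$ [G2, Proposition 17.12]; suppose that this is $K$. For $y\in M_n(R)$, define $\rho(y)\in\operatorname{Aff}K$ by $\tau\mapsto\tau([yR^n])/n$. Finitely generated submodules of projective $R$-modules are direct summands, so $\rho$ is subadditive. Also $\rho(-y)=\rho(y)$, and $\rho(1-e)=1-\rho(e)$ for idempotent $e$.

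We claim that for each $\alpha$ there is an idempotent matrix $e_\alpha$ with
$$\|\rho(e_\alpha)-(1+x_\alpha)/2\|<1/8.$$
The rational span of the image of $K_0(R)$ is dense in $\operatorname{Aff}K$. So we can choose $h\in K_0(R)$ and $m\ge1$ such that $0<\hat h/m<1$ on $K$, and $\hat h/m$ is at distance less than $1/8$ from $(1+x_\alpha)/2$.

An element that is strictly positive at all traces has a multiple in the positive cone [G3, Theorem 4.12]. (To apply this to a pre-ordered group, first factor out the intersection of the cone with its negative.) After scaling $h$ and $m$, we therefore have $h=[P]$ and $m[R]-h=[Q]$ for finitely generated projective modules $P$ and $Q$.

Then $P\oplus Q\oplus R^l\cong R^{m+l}$ for some $l$. By induction, $P^t\oplus Q^t\oplus R^l\cong R^{tm+l}$ for all $t$. The idempotent onto $P^t$ has $\rho=t\hat h/(tm+l)$, and taking $t$ large proves the claim.

At least $\aleph_2$ of the $e_\alpha$ have the same size. For these, put $d_{\alpha\beta}=2\rho(e_\alpha-e_\beta)$. Subadditivity gives (1), together with
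$$|\rho(e_\alpha)-\rho(e_\beta)|\le\rho(e_\alpha-e_\beta)\le\min\{\rho(e_\alpha)+\rho(e_\beta),\ 2-\rho(e_\alpha)-\rho(e_\beta)\}.$$
This yields (2), and again Proposition 3.1 is contradicted. •

The weight cannot be lowered. The following is essentially in [GH].

**PROPOSITION 3.4.** *A Choquet simplex $L$ of weight at most $\aleph_1$ is the tracial state space of a unital C\*-algebra, and the space of pseudo-rank functions of a regular ring.*

*Proof.* Take a dense subgroup $H$ of $\operatorname{Aff}L$ that contains $1$ and has cardinality at most $\aleph_1$. With the strict ordering, it is a dimension group with trace space $L$. Write $H$ as the union of a continuous chain $(H_\xi)_{\xi<\omega_1}$ of countable subgroups, each containing $1$ and closed under a fixed choice of interpolants.

Each $H_\xi$ is $K_0$ of a separable unital AF algebra [EHS], and unital positive maps between such groups lift to unital homomorphisms [E]. Lift the inclusions at successor stages, and take inductive limits at limit stages. The final algebra has tracial state space equal to the inverse limit of the trace spaces of the $H_\xi$, which is $L$. Using ultramatricial algebras in place of AF algebras gives the regular ring. •

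## 4 Maps from C\*-algebras

We now consider arbitrary bounded linear maps into $\operatorname{Aff}K$. Without positivity, nothing forces (2), so we use products of many factors in place of distances.

For self-adjoint contractions $a_\xi$ and a finite set $S$ of indices, let $a_S$ be the average of the products $\prod_{\xi\in S}a_\xi$ over all orderings of $S$. It is again a self-adjoint contraction. The following is a random sign estimate of a familiar kind.

**LEMMA 4.1.** *Let $2\le j\le n=|F|$. There are signs $\sigma_S$, indexed by the $j$-element subsets of $F$, such that for all self-adjoint contractions $(a_\xi)_{\xi\in F}$ in any C\*-algebra,*
$$\frac{j!}{n^j}\Big\|\sum_{|S|=j}\sigma_Sa_S\Big\|\le\Big(\frac{j!}{n}\Big)^{1/4}.$$

*Proof.* For $w\in F^{j-1}$, let $b_w$ be the corresponding ordered product. Define a matrix $M$ with rows indexed by $\xi\in F$ and columns by $w\in F^{j-1}$. If the entries of $(\xi,w)$ are distinct and form the set $S$, put $M_{\xi w}=\sigma_S$; otherwise put $M_{\xi w}=0$. Then
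$$j!\sum_S\sigma_Sa_S=\sum_{\xi,w}a_\xi M_{\xi w}b_w.$$
This is the product of a row, the matrix $M$, and a column. Its norm is therefore at most $n^{1/2}\,\|M\|\,n^{(j-1)/2}$.

Choose the signs independently and uniformly. We have
$$\|M\|^4\le\operatorname{tr}\big((MM^T)^2\big)=\sum_{\xi,\xi',w,w'}M_{\xi w}M_{\xi'w}M_{\xi w'}M_{\xi'w'}.$$
The terms with $\xi=\xi'$ contribute at most $n^{2j-1}$. In a nonzero term with $\xi\ne\xi'$, the set underlying $(\xi,w)$ omits $\xi'$. So the term has expectation zero unless this set also underlies $(\xi,w')$, that is, unless $w'$ is a permutation of $w$. There are at most $(j-1)!\,n^{j+1}$ such terms.

Since $j\ge2$, the total expectation is at most $j!\,n^{2j-1}$. Some choice of signs thus has $\|M\|\le(j!/n)^{1/4}n^{j/2}$, as required. •

**THEOREM 4.2.** *For each $\delta>0$, there is a positive integer $n$ with the following property. If $A$ is a C\*-algebra and $T:A_{sa}\to\operatorname{Aff}K_\kappa$ is linear with $\|T\|\le1$, then the image of the unit ball does not contain $\aleph_n$ elements at mutual distances at least $\delta$.*

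*In particular, the range of every bounded linear map $A_{sa}\to\operatorname{Aff}K_\kappa$ has density character at most $\aleph_\omega$.*

*Proof.* By the Stone–Weierstrass theorem, there is a real polynomial $p(t)=\sum_{j=2}^kc_jt^j$, with no constant or linear term, such that $|p(t)-t|\le\delta/8$ on $[-1,1]$. Choose $n\ge k$ so large that
$$\Big(\sum_j|c_j|\Big)\Big(\Big(\frac{k!}{n}\Big)^{1/4}+\frac{k^2+2}{n}\Big)<\frac\delta8.\tag{3}$$
Suppose that $|\Lambda|=\aleph_n$, and that $(a_\xi)_{\xi\in\Lambda}$ are self-adjoint contractions whose images are at mutual distances at least $\delta$.

(i) *Construction of switches.* Choose $g_\xi\in G$ within $\delta/8$ of $Ta_\xi$, and put $J_\xi=J(g_\xi)$. The cardinal $\aleph_n$ is regular and uncountable. By the $\Delta$-system lemma, we may shrink $\Lambda$, keeping its cardinality, so that all the intersections $J_\xi\cap J_{\xi'}$ with $\xi\neq\xi'$ equal one set $J_*$.

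Enumerate each $J_\xi\setminus J_*$. The constraints of the members of $J_\xi$ form a finite system of rational linear inequalities, in the variables $J_*$ and the enumerated variables. Moreover, $g_\xi$ is an affine form in the same variables, with integer coefficients. There are only countably many such systems and forms. Shrinking again, we may assume that they are the same for all $\xi$.

Distinct $g_\xi$ are at distance at least $3\delta/4$. Choose $\xi,\xi'$ and $\tau\in K$ with $\tau(g_\xi)-\tau(g_{\xi'})\ge3\delta/4$. The restrictions of $\tau$ to $J_\xi$ and $J_{\xi'}$ are two solutions of the common system, and they agree on $J_*$. Copying them to every $J_\zeta$ gives a family of switches with
$$\theta_\zeta^+(g_\zeta)-\theta_\zeta^-(g_\zeta)\ge3\delta/4\qquad(\zeta\in\Lambda).$$

(ii) *Choice of $F$.* For each $S\subset\Lambda$ with $2\le|S|\le k$, choose $g_S\in G$ within $1/n$ of $Ta_S$. By Lemma 2.2, there is an $n$-element set $F$ such that $F\cap\operatorname{supp}g_S\subseteq S$ for all such $S\subseteq F$.

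For a function $y:\{\pm1\}^F\to A_{sa}$, define
$$\mathcal L(y)=\mathbf E\,\omega_\eta\big(Ty(\eta)\big).$$
Then $\mathcal L$ is linear, and $|\mathcal L(y)|\le\max_\eta\|y(\eta)\|$. We apply it to powers of the self-adjoint contractions
$$s(\eta)=\frac1n\sum_{\xi\in F}\eta_\xi a_\xi.$$

(iii) *The first power is large.* We have $\omega_\eta(g_\xi)=\theta_\xi^{\eta_\xi}(g_\xi)$ for $\xi\in F$, so $\mathbf E[\eta_\xi\,\omega_\eta(g_\xi)]\ge3\delta/8$. Hence $\mathcal L(s)\ge\delta/4$. By functional calculus, $\|p(s(\eta))-s(\eta)\|\le\delta/8$, and therefore
$$\mathcal L(p(s))\ge\delta/8.\tag{4}$$

(iv) *The higher powers are small.* Fix $j$ with $2\le j\le k$, and put $c=j!/n^j$, so that $c\binom nj\le1$. In the expansion of $s(\eta)^j$, the terms with a repeated index have total norm at most $j^2/n$. The remaining terms sum to $c\sum_{|S|=j}\chi_S(\eta)a_S$. Thus
$$\Big|\mathcal L(s^j)-c\sum_{|S|=j}\mathbf E\big[\chi_S(\eta)\,\omega_\eta(g_S)\big]\Big|\le\frac{j^2+1}{n}.$$

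Take the signs $\sigma$ of Lemma 4.1, and apply Proposition 2.1 to both $\sigma$ and $-\sigma$. The functional $\psi=(\tau_\sigma-\tau_{-\sigma})/2$ has norm at most one, and
$$\psi(g_S)=\sigma_S\,\mathbf E\big[\chi_S(\eta)\,\omega_\eta(g_S)\big]\qquad(|S|=j).$$
Consequently,
$$\Big|c\sum_S\mathbf E\big[\chi_S(\eta)\,\omega_\eta(g_S)\big]\Big|=\Big|\psi\Big(c\sum_S\sigma_Sg_S\Big)\Big|\le c\,\Big\|\sum_S\sigma_Sa_S\Big\|+\frac1n\le\Big(\frac{j!}n\Big)^{1/4}+\frac1n.$$
So $|\mathcal L(s^j)|\le(k!/n)^{1/4}+(k^2+2)/n$. By (3), $|\mathcal L(p(s))|<\delta/8$, contradicting (4).

For the last assertion, normalize $T$, and choose a maximal $1/m$-separated subset of the image of the unit ball for each $m\ge1$. The union of these sets has cardinality at most $\aleph_\omega$, and its rational span is dense in the range. •

## 5 Consequences

**COROLLARY 5.1.** *If $\Psi$ is a continuous affine map from $K_\kappa$ to the state space of a C\*-algebra, then $\Psi(K_\kappa)$ has weight at most $\aleph_\omega$. In particular, $\Psi$ is not injective if $\kappa>\aleph_\omega$.*

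*Proof.* Let $Ta$ be the function $\tau\mapsto\Psi(\tau)(a)$. By Theorem 4.2, there is a set of at most $\aleph_\omega$ self-adjoint elements whose images are dense in the range of $T$. These elements separate the points of the compact space $\Psi(K_\kappa)$. •

So for $\kappa>\aleph_\omega$, the simplex $K_\kappa$ is not a simplex of KMS states. Nor is it any compact convex set of Radon probability measures on a compact space; that is, it does not embed in a Bauer simplex.

**COROLLARY 5.2.** *If $\kappa\ge\aleph_\omega$, no bounded linear map from the self-adjoint part of a C\*-algebra to $\operatorname{Aff}K_\kappa$ is onto. In particular, there is an $L^1$-predual of density character $\aleph_\omega$ that is not isomorphic to a quotient of any $C(X,\mathbf R)$.*

*Proof.* If such a map were onto, the image of the unit ball would contain all the $\varepsilon x_\alpha$, for some $\varepsilon>0$. These are $\kappa$ elements at mutual distance $2\varepsilon$, which contradicts Theorem 4.2. The dual of $\operatorname{Aff}K_\kappa$ is an $L^1$-space because $K_\kappa$ is a simplex. •

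Theorem 3.3 also applies to the group itself. For $\kappa=\aleph_2$, $(G,u)$ is a *simple* dimension group, free as an abelian group, that is not $(K_0(R),[R])$ for any regular ring $R$. The same holds for every other dimension group with the same trace space.

I do not know whether $\aleph_\omega$ can be lowered in the two corollaries, possibly by using a different simplex.

## 6 Another example

Finite supports also distinguish (a) from (b). Let $\Gamma$ be the group generated by involutions $v_\alpha$, for $\alpha<\kappa$, subject to the relations making all commutators central. It is locally finite, so $C^*(\Gamma)$ is a direct limit of finite-dimensional C\*-algebras.

We use the Mermin–Peres square [M], in which $X,Y,Z$ are the Pauli matrices:
$$\begin{matrix}X\otimes1&1\otimes X&X\otimes X\\ 1\otimes Z&Z\otimes1&Z\otimes Z\\ X\otimes Z&Z\otimes X&Y\otimes Y.\end{matrix}$$
Any two entries commute or anticommute. The entries of each line $S$ (a row or a column) commute, and their product is a sign $\sigma_S$. This sign is $-1$ for the last column and $1$ for the other five lines.

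**PROPOSITION 6.1.** *If $\kappa\ge\aleph_8$, the tracial state space of $C^*(\Gamma)$ is not affinely homeomorphic to the simplex of invariant measures of any family of continuous self-maps of a compact Hausdorff space $\Omega$.*

*Proof.* Suppose $\tau\mapsto\mu_\tau$ is such an affine homeomorphism, and put $\varepsilon=1/20$. By Lemma 3.2, there are continuous functions $a_\alpha:\Omega\to[-1,1]$ with $|\mu_\tau(a_\alpha)-\tau(v_\alpha)|\le\varepsilon$ for all $\tau$. For each three-element set $S$, choose a self-adjoint $g_S$ in the group algebra with $|\mu_\tau(a_S)-\tau(g_S)|\le\varepsilon$ for all $\tau$. Write $g_S$ using finitely many generators, with indices in a set $\varphi(S)$.

Lemma 2.2 gives a nine-element set $F$, which we arrange in a square. Represent $\Gamma$ on $\mathbf C^4$ by sending the $v_\alpha$ with $\alpha\in F$ to the displayed matrices, and all other generators to $1$. Let $\tau$ be the normalized trace of this representation.

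Fix a line $S$, and diagonalize its three matrices simultaneously. Since $F\cap\varphi(S)\subseteq S$, the number $\tau(g_S)$ is an average of values $\chi(g_S)$, where $\chi:\Gamma\to\{\pm1\}$ is a homomorphism with $\prod_{\alpha\in S}\chi(v_\alpha)=\sigma_S$.

For such a $\chi$, the function $a_\alpha-\chi(v_\alpha)$ has constant sign, so $\mu_\chi(|a_\alpha-\chi(v_\alpha)|)\le\varepsilon$. Hence $|\mu_\chi(a_S)-\sigma_S|\le3\varepsilon$, and so $|\chi(g_S)-\sigma_S|\le4\varepsilon$. It follows that $|\mu_\tau(a_S)-\sigma_S|\le5\varepsilon$. Summing over the six lines,
$$\mu_\tau\Big(\sum_S\sigma_Sa_S\Big)\ge6-30\varepsilon>4.$$

However, $\sum_S\sigma_S\prod_{\alpha\in S}t_\alpha\le4$ on $[-1,1]^F$. Indeed, the expression is affine in each variable, so it attains its maximum at a vertex. There the six terms are signs with product $-1$. This is a contradiction. •
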